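\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\ph}{\varphi}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\Rea}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{The Strong-Coupling Nagaoka Polaron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one hole in the $t$--$J$ antiferromagnet in dimension $d\ge2$, in the limit $t/J\to\infty$ and uniformly in the volume. To leading order, the energy of the hole above the band edge is given by a Faber--Krahn functional. The spin correlations around the hole converge to those of a fully polarized ball of radius proportional to $(t/J)^{1/(d+2)}$. This proves the Nagaoka polaron picture. As an application, Nagaoka's theorem for the Hubbard model on a torus of side $L$ is shown to hold for $U/t\ge CL^{d+2}$ and to fail for $U/t\le cL^{d+2}$.
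\end{abstract}

\section{Introduction}

Our aim is to find out what remains of Nagaoka's ferromagnetism when the repulsion between the electrons is large but finite. We show that a single hole in a large antiferromagnet polarizes a ball of spins completely, and we determine the radius of this ball and the energy of the hole asymptotically. The same estimates tell us, up to a constant factor, how strong the repulsion must be for a finite system to be polarized as a whole.

Consider the Hubbard model with hopping amplitude $t$ and repulsion $U$ on a cubic torus of side $L$ in dimension $d\ge2$, with one electron less than there are sites. Nagaoka \cite{Na} and Thouless \cite{Th} discovered that for $U=\infty$ the ground states have maximal spin. For finite $U$, the kinetic energy of the hole competes with an antiferromagnetic exchange interaction of strength $J=4t^2/U$, and the standard description of this competition is the $t$--$J$ model. Since the 1960s the expected outcome has been a ferromagnetic bubble in which the hole is trapped, known as the ferron or Nagaoka polaron \cite{Nv,WA}.

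In formulas, let $E_0$ and $E_1$ be the ground state energies of the $t$--$J$ model with no hole and with one hole, and let $R=(t/J)^{1/(d+2)}$. The prediction is that, in a large volume,
\begin{equation}\label{conj}
 E_1-E_0=-2dt+\frac{t}{R^2}\big(E_P+o(1)\big),\qquad (R\to\infty),
\end{equation}
where
\begin{equation}\label{pekar}
 E_P=\inf\big\{\lambda(\Omega)+e_\infty|\Omega| \;:\; \Omega\subset\R^d\ \text{open and bounded}\big\}.
\end{equation}
Here $\lambda(\Omega)$ is the lowest Dirichlet eigenvalue of $-\Delta$ in $\Omega$, and $-Je_\infty=\lim_{L\to\infty}E_0/L^d$ is the energy per site of the Heisenberg antiferromagnet. By the Faber--Krahn inequality, the infimum is attained by the ball $B$ whose radius $r$ satisfies
$$
 r^{d+2}=\frac{2\lambda(B_1)}{d\,e_\infty|B_1|},\qquad E_P=\Big(1+\frac2d\Big)\frac{\lambda(B_1)}{r^2},
$$
$B_1$ being the unit ball. For $d=2$ the numerical value $e_\infty\approx1.17$ gives the energy $-4t+9.2\sqrt{Jt}$ and the radius $1.12\,(t/J)^{1/4}$. White and Affleck \cite{WA} compared this prediction with density matrix renormalization group calculations, and small polarons of this kind have been imaged with cold atoms in triangular lattices \cite{Le,Pr}. The upper bound in \eqref{conj} follows from an obvious trial state. To our knowledge no lower bound of the correct order has been available, and no proof that the bubble forms.

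In the present paper we establish \eqref{conj} in the form
\begin{equation}\label{main}
 \Big|\frac{R^2}{t}\big(E_1-E_0+2dt\big)-E_P\Big|\le C\Big(R^{-\kappa}+\frac{R^2}{L^2}\Big),\qquad \kappa=\frac{2}{3d+6},
\end{equation}
for all $L\ge R\ge R_0$, with constants depending on $d$ only (Theorem~\ref{thm:energy}). We also compute the limit of the hole--spin--spin correlations on the scale $R$. They are those of a saturated ferromagnet filling a translate of $RB$, with the hole in the Dirichlet ground state of this ball and no magnetization outside it (Theorem~\ref{thm:shape}).

Both statements carry over to the Hubbard model as long as $L^d\le U/t$, a range which contains volumes much larger than the polaron. Moreover, Nagaoka's theorem holds down to $U/t$ of order $L^{d+2}$ and no further (Theorem~\ref{thm:hubbard}). Its validity for large finite $U$ was known from continuity, but without a useful estimate on $U$; see \cite{Ta2}.

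The method comes from the theory of the Fr\"ohlich polaron. Lieb and Thomas \cite{LT} obtain Pekar's energy as a lower bound by localizing the electron, passing to finitely many block modes, and making these modes classical with coherent states. Griesemer and Wellig \cite{GW} observed that this scheme needs no translation invariance and survives the replacement of the gradient by a covariant derivative. We apply their observation to a connection which is itself a quantum observable: the kinetic energy of the hole is a covariant Dirichlet form whose parallel transport permutes the spins. The exchange energies of blocks of spins serve as block modes. What confines the hole to the ferromagnetic blocks is a Poincar\'e inequality for this connection, Lemma~\ref{lm:path}. Its local input is the connectivity argument of Nagaoka and Tasaki \cite{Na,Ta1}. Its global input is the path method of \cite{DS}, which was applied to the fifteen puzzle in \cite{MR}. The variational problem \eqref{pekar} is familiar from the work of Donsker and Varadhan on the Wiener sausage \cite{DV}.

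Earlier rigorous extensions of Nagaoka's theorem, to other lattices \cite{Ta1,BSL} and to positive temperature \cite{AL}, concern $U=\infty$. We do not treat a positive density of holes, where phase separation is expected \cite{EKL}. Nor do we remove the restriction $L^d\le U/t$ for the Hubbard model. For the $t$--$J$ model there is no upper restriction on $L$.

\section{The Lower Bound}

From now on $t=1$, so that $J=R^{-d-2}$. The letters $C$ and $c$ stand for positive constants depending on $d$ only. Let $\Lambda=(\Z/L\Z)^d$ with $d\ge2$ and $L\ge4$ even. A bond is an unordered pair of nearest neighbors. The $t$--$J$ Hamiltonian is given by the quadratic form of
$$
 H=-\sum_{\text{bonds }\{x,y\}}\ \sum_{s=\uparrow,\downarrow}\big(c^*_{xs}c_{ys}+c^*_{ys}c_{xs}\big)+J\sum_{\text{bonds }\{x,y\}}\Big(S_x\cdot S_y-\frac14n_xn_y\Big)
$$
on the fermionic states without doubly occupied sites. Here $n_x$ and $S_x$ are the number and the spin of the electrons at $x$. For $\nu=0,1$, $E_\nu$ is the lowest energy of $L^d-\nu$ electrons.

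Let $\SSS=(\C^2)^{\otimes\Lambda}$. Permutations of $\Lambda$ act unitarily on $\SSS$. If $\pi_{ab}$ is the transposition of two sites $a\ne b$, then
$$
 P_{ab}:=\tfrac12(1-\pi_{ab})=\tfrac14-S_a\cdot S_b
$$
projects onto their singlet state. For $A\subset\Lambda$ let $X_A$ be the sum of $P_{ab}$ over the bonds contained in $A$, and let $X=X_\Lambda$. Then $E_0=-J\|X\|$.

To write the one-hole problem as a polaron model we give the hole an auxiliary spin, which does not enter the Hamiltonian. Let $|\sigma\rangle=\prod_yc^*_{y\sigma_y}|0\rangle$, with a fixed order of the factors. The map
$$
 \delta_x\otimes|\sigma\rangle\ \mapsto\ (-1)^{x_1+\dots+x_d}\,c_{x\sigma_x}|\sigma\rangle\otimes|\sigma_x\rangle
$$
is unitary from $\ell^2(\Lambda;\SSS)$ onto the tensor product of the one-hole space with $\C^2$. In this representation, a hop of the hole from $x$ to $y$ acts on $\SSS$ as $-\pi_{xy}$. Therefore
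\begin{equation}\label{form}
 \sprod{\psi}{(H+2d)\psi}=\DD(\psi)-J\sprod{\psi}{\bar X\psi},\qquad
 \DD(\psi):=\sum_{\text{bonds }\{x,y\}}\|\psi(x)-\pi_{xy}\psi(y)\|^2,
\end{equation}
where $(\bar X\psi)(x)=X_{\Lambda\setminus\{x\}}\psi(x)$. Note that $\bar X\le X$. We write $\DD_A$ for the part of $\DD$ coming from the bonds in $A$. For scalar functions, $\DD$ denotes the ordinary Dirichlet form. If $\phi(x)=\|\psi(x)\|$, then the diamagnetic inequality $\DD(\phi)\le\DD(\psi)$ holds.

\begin{prop}\label{prop:lower}
There exists $R_0=R_0(d)$ such that for $L\ge R\ge R_0$,
$$
 R^2(E_1-E_0+2d)\ge E_P-C\big(R^{-\kappa}+R^2/L^2\big).
$$
\end{prop}

The proof takes four lemmas. The first one contains all that we need to know about the antiferromagnet in this section. Let $e_L=\|X\|/L^d$, and let $|\partial A|$ be the number of bonds with exactly one end in $A$.

\begin{lemma}\label{lm:cut}
If $A_1,\dots,A_n\subset\Lambda$ are disjoint, then $\sum_i\|X_{A_i}\|\le\|X\|$. For every $A\subset\Lambda$,
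\begin{equation}\label{cut}
 \big|\,\|X_A\|-e_L|A|\,\big|\le\tfrac12|\partial A|.
\end{equation}
The limit $e_\infty=\lim e_L\ge d/2$ exists, and $|e_L-e_\infty|\le C/L$. For a cube $\beta$ of side $\ell<L$ we have $\big|\|X_\beta\|-e_\infty\ell^d\big|\le d\ell^{d-1}$.
\end{lemma}

\begin{proof}
The first claim follows by testing $X$ in a product state, since $P_{ab}\ge0$. The normalized trace over the top eigenspace of $X$ has all the symmetries of the torus, so it gives each bond the value $e_L/d\le1$. As $A$ contains $d|A|-|\partial A|/2$ bonds, $\|X_A\|\ge e_L|A|-|\partial A|/2$. This bound for $\Lambda\setminus A$, together with the first claim, gives the other half of \eqref{cut}.

Applying \eqref{cut} to a cube of side $L-1$ in two tori of sides $L\le L'$, we find $|e_L-e_{L'}|\le2d/(L-1)$. The N\'eel state shows that $e_L\ge d/2$. The last claim is \eqref{cut} in the limit $L\to\infty$.
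\end{proof}

Next we show that \emph{singlets cost kinetic energy}, even at a distance from the hole. Let $N(p)$ be the cube of $3^d$ sites centered at $p$, and let $A^+=\bigcup_{p\in A}N(p)$.

\begin{lemma}\label{lm:path}
Let $A$ be a cube, or a ball centered at a lattice site, contained in a cube of side $n\le L/2$. Alternatively, let $A=\Lambda$ and $n=L$. Then for all $\chi:\Lambda\to\SSS$,
\begin{align}
 \sum_{x\in A}\sprod{\chi(x)}{X_{A\setminus\{x\}}\chi(x)}&\le Cn^{d+2}\,\DD_{A^+}(\chi),\label{path1}\\
 \sum_{x,a,b\in A\ \mathrm{distinct}}\|P_{ab}\chi(x)\|^2&\le Cn^{2d+2}\,\DD_{A^+}(\chi).\label{path2}
\end{align}
\end{lemma}

\begin{proof}
Let $N=N(p)$ and suppose first that $\DD_N(\chi)=0$. Moving the hole once around a plaquette of $N$ with corner $x$ shows that $\chi(x)$ is invariant under a cyclic permutation of the other three corners. Three spins $\frac12$ have no totally antisymmetric state, so $\chi(x)$ is symmetric in these three spins.

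For a bond $\{a,b\}\subset N$, the function $x\mapsto\|P_{ab}\chi(x)\|$ is constant on the connected set $N\setminus\{a,b\}$. It vanishes when $x$, $a$ and $b$ share a plaquette, and hence everywhere on this set. Since $N\setminus\{x\}$ is connected, $\chi(x)$ is symmetric in all spins of $N\setminus\{x\}$. Combined with $\chi(x)=\pi_{xy}\chi(y)$ for bonds, this gives
$$
 \chi(\tau x)=\tau\chi(x)\qquad\text{for all $x\in N$ and all permutations $\tau$ of $N$.}
$$

Now let $\chi$ be arbitrary and set $\theta(p)=\DD_{N(p)}(\chi)^{1/2}$. The form $\DD_N$ is given by a fixed finite matrix tensored with the identity on the spins outside $N$. Hence the restriction of $\chi$ to $N$ lies within distance $C\theta(p)$ of the kernel just described. For distinct $x,a,b$ put $u(x,a,b)=\|P_{ab}\chi(x)\|$. It follows that
\begin{itemize}
\item[(i)] $u(x,a,b)\le C\theta(p)$ if $x,a,b\in N(p)$;
\item[(ii)] $|u(\tau x,\tau a,\tau b)-u(x,a,b)|\le C\theta(p)$ if $x\in N(p)$ and $\tau$ permutes only sites of $N(p)$.
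\end{itemize}

Let $\gamma$ be a self-avoiding path from $x$ to $a$, and $\gamma'$ one from $a$ to $b$. Using (ii), move the hole along $\gamma$ until it first becomes a neighbor of $a$ or $b$. Suppose it is a neighbor of $a$; in the other case exchange $a$ with $b$ and reverse $\gamma'$. Write $\gamma'=(p_0,\dots,p_m)$ with $p_0=a$. As long as $b\notin N(p_i)$, apply (ii) with a permutation of $N(p_i)$ that takes the hole to $p_i$ and the marked site $p_i$ to $p_{i+1}$. Once $b\in N(p_i)$, apply (i). The result is
\begin{equation}\label{along}
 u(x,a,b)\le C\sum_{p\in\gamma}\theta(p)+C\sum_{p\in\gamma'}\theta(p).
\end{equation}

We join two points of $A$ by correcting one coordinate after the other. In a ball, the coordinates whose distance from the center decreases are corrected first, so that the path stays in $A$. Each path has at most $dn$ sites, and each site lies on at most $Cn^{d+1}$ paths. Square \eqref{along}, use the Schwarz inequality, and sum over $x,a,b$. Since $\sum_{p\in A}\theta(p)^2\le C\DD_{A^+}(\chi)$, this proves \eqref{path2}. For \eqref{path1} we sum over bonds $\{a,b\}$ only, and take the bond itself for $\gamma'$.
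\end{proof}

We now \emph{localize the hole} and pass to \emph{block modes}. Let $L\ge R\ge R_0$. Let $\ell$ be the smallest even integer with $\ell\ge R^{3/4}$, let $\delta=R^{-1/3}$, and let $M$ be the largest multiple of $\ell$ with
$$
 M\le\min\{R^{1+\kappa/2},L/2\}.
$$
For $y\in\Lambda$ let $Q_y=Q_0+y$, where $Q_0$ is a cube of side $M$ around the origin. Divide $Q_y$ into cubes $\beta$ of side $\ell$, called blocks. The block modes are the commuting operators
$$
 v_\beta:=X_\beta/\|X_\beta\|,\qquad 0\le v_\beta\le1 .
$$
Let $\zeta(x)$ be proportional to $\prod_i\cos(3\pi x_i/M)$ for $\max_i|x_i|\le M/6$ and zero otherwise, with $\sum_x\zeta(x)^2=1$. Let $g(s)=\sqrt{2/\delta}\,\sin(\pi s/\delta)$ for $0\le s\le\delta$ and $g(s)=0$ otherwise. For a normalized $\psi$ and real numbers $z=(z_\beta)_{\beta\subset Q_y}$ set
$$
 \psi_{y,z}(x):=\zeta(x-y)\prod_{\beta\subset Q_y}g(v_\beta-z_\beta)\,\psi(x).
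$$
This takes the place of the coherent state decomposition in \cite{LT,GW}. Since $\int g^2=1$, the weights $\|\psi_{y,z}\|^2dz$ define a probability measure $\PP$ on the pairs $\alpha=(y,z)$.

For $\psi_{y,z}\ne0$ we put $\psi_\alpha=\psi_{y,z}/\|\psi_{y,z}\|$. We also put $m_\alpha(x)=1-\max\{z_\beta,0\}$ for $x\in\beta$, and $m_\alpha=0$ outside $Q_y$. Then $0\le m_\alpha\le1$, and all the vectors $\psi_\alpha(x)$ lie in the spectral subspace where
\begin{equation}\label{window}
 m_\alpha|_\beta-\delta\le1-v_\beta\le m_\alpha|_\beta\qquad\text{for every block $\beta$.}
\end{equation}
Finally, let
$$
 \FF(\alpha):=R^2\DD(\psi_\alpha)+e_\infty R^{-d}\sum_xm_\alpha(x).
$$

\begin{lemma}\label{lm:block}
For every normalized $\psi$,
$$
 R^2\sprod{\psi}{(H-E_0+2d)\psi}\ge\int\FF(\alpha)\,\PP(d\alpha)-C\big(R^{-\kappa}+R^2/L^2\big).
$$
\end{lemma}

\begin{proof}
Expand the squares in $\DD$. After summation over $y$ and integration over $z$, the cutoffs affect only the terms $-2\Rea\sprod{\psi(x)}{\pi_{xx'}\psi(x')}$. The localization multiplies them by $\sum_y\zeta(x-y)\zeta(x'-y)=1-O(M^{-2})$. The integration over $z_\beta$ replaces $\pi_{xx'}$ by $\Phi_\beta(\pi_{xx'})$, where
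$$
 \Phi_\beta(Y)=\int g(v_\beta-z)\,Y\,g(v_\beta-z)\,dz=\int|\hat g(s)|^2\,e^{isv_\beta}Ye^{-isv_\beta}\,ds .
$$
The maps $\Phi_\beta$ are commuting contractions, and $\Phi_\beta$ fixes $\pi_{xx'}$ unless $\beta$ contains $x$ or $x'$. Since $|\hat g|^2$ is even, Taylor's formula gives
$$
 \|\Phi_\beta(\pi_{xx'})-\pi_{xx'}\|\le\tfrac12\|g'\|_2^2\,\big\|[v_\beta,[v_\beta,\pi_{xx'}]]\big\|\le C\delta^{-2}\ell^{-2d}.
$$
Here we used that only a bounded number of terms of $X_\beta$ contribute to each commutator, and that $\|X_\beta\|\ge c\ell^d$. It follows that
\begin{equation}\label{kin}
 \int\DD(\psi_\alpha)\,\PP(d\alpha)\le\DD(\psi)+CM^{-2}+C\delta^{-2}\ell^{-2d}.
\end{equation}

At most $CM^d/\ell$ bonds lie neither in a block nor in $\Lambda\setminus Q_y$. By Lemma~\ref{lm:cut}, for every $y$,
$$
 \|X\|-X\ge\sum_\beta\big(\|X_\beta\|-X_\beta\big)-CM^d/\ell\ge e_\infty\ell^d\sum_\beta(1-v_\beta)-CM^d/\ell .
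$$
Take the expectation in $\zeta(\cdot-y)\psi$ and sum over $y$. The right-hand side commutes with all the $v_\beta$, so \eqref{window} yields
\begin{equation}\label{pot}
 \sprod{\psi}{(\|X\|-X)\psi}\ge e_\infty\int\sum_xm_\alpha(x)\,\PP(d\alpha)-CM^d(\ell^{-1}+\delta).
\end{equation}
We insert \eqref{kin} and \eqref{pot} into \eqref{form} and use $\bar X\le X$ and $R^2J=R^{-d}$. The errors are
$$
 \frac{R^2}{M^2}\le C\Big(R^{-\kappa}+\frac{R^2}{L^2}\Big),\qquad \frac{R^2}{\delta^2\ell^{2d}}\le R^{-1/3},\qquad \frac{M^d}{R^d}\Big(\frac1\ell+\delta\Big)\le2R^{d\kappa/2-1/3}=2R^{-\kappa}.
$$
Since $\kappa\le1/6$, the lemma follows.
\end{proof}

It remains to compare $\FF$ with \eqref{pekar}. Fix $\alpha$ and identify $Q_y$ with a cube in $\Z^d$. Let $\phi(x)=\|\psi_\alpha(x)\|$, and let $\tilde\phi$ be the multilinear interpolation of $\phi$. On $\R^d$ we define
$$
 \ph(\xi)=R^{d/2}\tilde\phi(R\xi),\qquad \ph^{\rm step}(\xi)=R^{d/2}\phi(\lfloor R\xi\rfloor),\qquad \mu(\xi)=m_\alpha(\lfloor R\xi\rfloor).
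$$
By Jensen's inequality in each lattice cell, $\int|\nabla\ph|^2\le R^2\DD(\phi)$. Moreover, $\|\ph-\ph^{\rm step}\|_2^2\le C\DD(\phi)$.

\begin{lemma}\label{lm:FK}
For every $\alpha$ we have $\FF(\alpha)\ge E_P-CR^{-1/6}$.
\end{lemma}

\begin{proof}
We may assume $\FF(\alpha)\le E_P+1$. Then $\DD(\psi_\alpha)\le CR^{-2}$ and $\int\mu\le C$. Apply \eqref{path1} to each block, and bound the $2d$ bonds at the hole by one each. In view of \eqref{window},
$$
 \sum_x(1-m_\alpha(x))\phi(x)^2\le\sum_\beta\sum_{x\in\beta}\sprod{\psi_\alpha(x)}{v_\beta\psi_\alpha(x)}\le C\ell^2\DD(\psi_\alpha)+C\ell^{-d}\le CR^{-1/2}.
$$
Hence $\int(1-\mu)\ph^2\le CR^{-1/2}$, while $\|\ph\|_2=1+O(R^{-1})$. Let $h=R^{-1/6}$ and $\Omega=\{\ph>h\}$. Then
\begin{equation}\label{omega}
 \int_\Omega(1-\mu)\le Ch^{-2}R^{-1/2}=Ch,\qquad
 \int\min\{\ph,h\}^2\le h^2\!\int\mu+\int(1-\mu)\ph^2\le Ch^2 .
\end{equation}
So the function $(\ph-h)_+\in H_0^1(\Omega)$ has norm at least $1-Ch$. In particular $\lambda(\Omega)\le C$, and
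\begin{equation}\label{chain}
 R^2\DD(\psi_\alpha)\ge R^2\DD(\phi)\ge\int|\nabla\ph|^2\ge\lambda(\Omega)-Ch,\qquad
 \int\mu\ge|\Omega|+\int_{\Omega^c}\mu-Ch .
\end{equation}
Thus $\FF(\alpha)\ge\lambda(\Omega)+e_\infty|\Omega|-Ch\ge E_P-Ch$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:lower}}]
Apply Lemma~\ref{lm:block} to a ground state, and then use Lemma~\ref{lm:FK} and $\kappa\le1/6$.
\end{proof}

\section{The Strong Coupling Limit}

We can now prove the two results on the $t$--$J$ model announced in the introduction. Let $B$ be the minimizing ball of \eqref{pekar}, centered at the origin. Let $\ph_B\ge0$ be its normalized Dirichlet ground state, extended by zero.

\begin{theorem}\label{thm:energy}
Let $d\ge2$. There are constants $C$ and $R_0$ such that for all $R\ge R_0$ and all even $L\ge R$,
$$
 \big|R^2(E_1-E_0+2d)-E_P\big|\le C\big(R^{-\kappa}+R^2/L^2\big).
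$$
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:lower} only the upper bound is missing. Let $\phi$ be a normalized scalar function supported in $A\subset\Lambda$. Let $\psi(x)$ be $\phi(x)$ times the state in which all spins in $A$ point up and the others form a top eigenvector of $X_{\Lambda\setminus A}$. Then \eqref{form} gives
\begin{equation}\label{trial}
 E_1+2d\le\DD(\phi)-J\|X_{\Lambda\setminus A}\|.
\end{equation}
If $L\ge4rR$, take $A=\Z^d\cap RB$ and $\phi(x)$ proportional to $\ph_B(x/R)$. As $\ph_B$ is Lipschitz, and smooth on $\overline B$, we have $R^2\DD(\phi)\le\lambda(B)+C/R$. By Lemma~\ref{lm:cut},
$$
 \|X\|-\|X_{\Lambda\setminus A}\|\le e_\infty|B|R^d+CR^{d-1}.
$$
Hence $R^2(E_1-E_0+2d)\le E_P+C/R$. If $R\le L<4rR$, the choice $A=\Lambda$ with constant $\phi$ gives the upper bound $R^2J\|X\|\le C$, which is enough.
\end{proof}

To describe the polaron itself, let $q_x$ be the projection onto the states in which the site $x$ is empty. For real $f\in C_c(\R^d)$ we define
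$$
 \mathbf S_x(f)=R^{-d}\sum_{a}f\Big(\frac{a-x}{R}\Big)S_a,\qquad G(f)=\sum_xq_x\,\mathbf S_x(f)^2,
$$
where $a-x$ stands for its shortest representative in $\Z^d$. Thus $G(f)$ is the squared magnetization seen from the hole on the scale $R$.

\begin{theorem}\label{thm:shape}
Let $R\to\infty$ and $L/R\to\infty$. Let $\Psi$ be normalized one-hole states with $R^2\sprod{\Psi}{(H-E_0+2d)\Psi}\to E_P$, for example ground states. Then for all real $f\in C_c(\R^d)$,
\begin{equation}\label{shape}
 \sprod{\Psi}{G(f)\Psi}\ \to\ \int_B\ph_B(\xi)^2\Big(\frac12\int_Bf(\xi'-\xi)\,d\xi'\Big)^2d\xi .
\end{equation}
\end{theorem}

For instance, if $f=1$ on $2B$, the limit is $(|B|/2)^2$, the squared spin of a completely polarized ball. Two lemmas are needed for the proof. The first says that blocks of nearly optimal exchange energy carry almost no magnetization. Let $S_\beta=\sum_{a\in\beta}S_a$.

\begin{lemma}\label{lm:mag}
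For every block, $S_\beta^2\le C\ell^{2d}(1-v_\beta+\ell^{-1})$.
\end{lemma}

\begin{proof}
We use Gaussian domination \cite{DLS,KLS}: on a torus of even side, for all real numbers $w_a$, the lowest eigenvalue of
$$
 \sum_{\text{bonds }\{a,b\}}\Big(S_a\cdot S_b-(w_a+w_b)(S^3_a+S^3_b)+\tfrac12(w_a+w_b)^2\Big)
$$
is at least its value for $w=0$. Close $\beta$ up to a torus, and let $X'$ be the sum of $P_{ab}$ over the bonds of this torus. For constant $w$ we obtain
$$
 \|X'\|-X'\ge4dwS^3_\beta-2dw^2\ell^d .
$$
Optimizing $w$ on each eigenspace of $S^3_\beta$, which commutes with $X'$, gives $\|X'\|-X'\ge2d\ell^{-d}(S^3_\beta)^2$. The same holds for the other two components of the spin. Since $0\le X'-X_\beta\le d\ell^{d-1}$, the lemma follows.
\end{proof}

The second lemma describes approximate minimizers of $\FF$, in the notation of Lemma~\ref{lm:FK}.

\begin{lemma}\label{lm:compact}
Let $R\to\infty$ and $L/R\to\infty$, and let $\psi$ and $\alpha$ vary in such a way that $\FF(\alpha)\to E_P$. Then, after suitable lattice translations,
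\begin{itemize}
\item[(a)] $\mu\to1_B$ in $L^1(\R^d)$ and $\ph\to\ph_B$ in $L^2(\R^d)$;
\item[(b)] for each $0<\rho<1$ and $A=\Z^d\cap\rho RB$,
$$
 R^{-2d}\sum_{x,a,b\in A\ \mathrm{distinct}}\|P_{ab}\psi_\alpha(x)\|^2\to0 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{chain}, $\lambda(\Omega)+e_\infty|\Omega|\to E_P$ and $\int_{\Omega^c}\mu\to0$. The Faber--Krahn inequality then forces $|\Omega|\to|B|$ and $\lambda(\Omega)\to\lambda(B)$. Using \eqref{chain} once more,
\begin{equation}\label{equal}
 \lim R^2\DD(\psi_\alpha)=\lim R^2\DD(\phi)=\lambda(B).
\end{equation}
The quantitative Faber--Krahn inequality \cite{BDV} states that
$$
 |\Omega|^{2/d}\lambda(\Omega)-|B|^{2/d}\lambda(B)\ge c\,\inf_{B'}\frac{|\Omega\triangle B'|^2}{|\Omega|^2},
$$
where $B'$ runs over the balls of volume $|\Omega|$. So after translations $|\Omega\triangle B|\to0$. With \eqref{omega} this gives $\mu\to1_B$.

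The functions $(\ph-h)_+$ are bounded in $H^1$ and vanish outside $\Omega$. By the H\"older and Sobolev inequalities, their $L^2$-norms outside $B$ tend to zero. By Rellich's theorem, every subsequence has a further subsequence converging in $L^2$. Its limit is a nonnegative normalized element of $H_0^1(B)$ with Dirichlet integral at most $\lambda(B)$, and hence equals $\ph_B$. By \eqref{omega}, $\ph\to\ph_B$ as well.

(b) Fix $\rho<\rho'<1$ and $0<k_0<\inf_{\rho'B}\ph_B$, and set $k=k_0R^{-d/2}$. Write $\phi=\phi_1+\phi_2$ with $\phi_1=\min\{\phi,k\}$. Both parts are nondecreasing functions of $\phi$, so $\DD(\phi)\ge\DD(\phi_1)+\DD(\phi_2)$. By (a), their rescaled interpolations converge in $L^2$ to $\min\{\ph_B,k_0\}$ and $(\ph_B-k_0)_+$. The first of these limits is constant on $\rho'B$. By lower semicontinuity,
$$
 \liminf R^2\big(\DD(\phi_1)-\DD_{A^+}(\phi_1)+\DD(\phi_2)\big)\ge\int|\nabla\ph_B|^2=\lambda(B).
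$$
Comparison with \eqref{equal} shows that $\DD_{A^+}(\phi_1)=o(R^{-2})$.

Let $\chi=\psi_\alpha/\max\{\phi,k\}$, so that $\|\chi(x)\|=\phi_1(x)/k$. On each bond we use the identity
$$
 \|p-p'\|^2=(\|p\|-\|p'\|)^2+2\big(\|p\|\|p'\|-\Rea\sprod{p}{p'}\big),
$$
whose last term is nonnegative and homogeneous in each of $p$ and $p'$. Together with \eqref{equal} it gives
$$
 k^2\DD_{A^+}(\chi)\le\DD_{A^+}(\phi_1)+\DD(\psi_\alpha)-\DD(\phi)=o(R^{-2}).
$$
Fix $k_1>\max\ph_B$. By \eqref{path2}, the sites $x$ with $\phi(x)\le k_1R^{-d/2}$ contribute at most $Ck_1^2R^{2-d}\DD_{A^+}(\chi)=o(1)$ to the expression in (b). The other sites contribute at most $C$ times the sum of $\phi(x)^2$ over them. This sum tends to zero because $\ph^{\rm step}\to\ph_B$ in $L^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:shape}}]
Let $\psi$ represent $\Psi\otimes|{\uparrow}\rangle$. Constants may now depend on $f$. The operators $\mathbf S_x(f)$ and $G(f)$ are uniformly bounded. Including the auxiliary spin in $\mathbf S_x(f)$ changes them by $O(R^{-d})$ in norm, and we do so.

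The operator $G(f)$ commutes with $\zeta(\cdot-y)$. On each block of $Q_y$, replace $f((a-x)/R)$ by its value at one site of the block. Since $\ell/R\to0$, this changes $\mathbf S_x(f)$ by $o(1)$ in norm. The new operator commutes with every $v_\beta$, because $X_\beta$ commutes with $S_\beta$. Therefore
$$
 \sprod{\psi}{G(f)\psi}=\int\sprod{\psi_\alpha}{G(f)\psi_\alpha}\,\PP(d\alpha)+o(1).
$$
By Lemmas~\ref{lm:block} and \ref{lm:FK}, $\FF\to E_P$ in probability. It thus suffices to prove \eqref{shape} for $\psi_\alpha$, along any sequence to which Lemma~\ref{lm:compact} applies.

Take $\rho$ and $A$ as in that lemma. The sites $x\notin A$ contribute at most $C(1-\rho)+o(1)$. Let $x\in A$ with $\phi(x)\ne0$. Since $M/R\to\infty$, all spins occurring in $\mathbf S_x(f)$ lie in $Q_y$. We split them into three groups.

First, consider the blocks disjoint from $RB$. By Lemma~\ref{lm:mag} and \eqref{window}, their part of $\mathbf S_x(f)$ maps $\psi_\alpha(x)$ to a vector of norm at most
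$$
 \Big(C\int_{\{|\xi|\le C\}\setminus B}(\mu+\ell^{-1})^{1/2}\,d\xi+o(1)\Big)\phi(x)=o(1)\,\phi(x).
$$
Second, the remaining spins outside $A$ give an operator of norm at most $C(1-\rho)+o(1)$. Third, for the spins in $A$, Lemma~\ref{lm:compact}(b) allows us to replace $S_a\cdot S_b=\frac14-P_{ab}$ by $\frac14$, with a total error $o(1)$. The terms in which two of $x,a,b$ coincide are $O(R^{-d})$.

By Lemma~\ref{lm:compact}(a), what is left converges to the right-hand side of \eqref{shape} with both integrals restricted to $\rho B$. Letting $\rho\to1$ completes the proof.
\end{proof}

\section{Ferromagnetism at Finite Repulsion}

The Hubbard Hamiltonian on $\Lambda$ is
$$
 H^U=T+UD,\qquad T=-\sum_{\text{bonds }\{x,y\}}\sum_s\big(c^*_{xs}c_{ys}+c^*_{ys}c_{xs}\big),\qquad D=\sum_xn_{x\uparrow}n_{x\downarrow}.
$$
Let $E^U_\nu$ be its lowest eigenvalue for $L^d-\nu$ electrons, $\nu=0,1$. We compare it with the $t$--$J$ model at $J=4/U$, so that $R=(U/4)^{1/(d+2)}$. The condition $L^d\le U$ below permits $L$ to be as large as $R^{1+2/d}$.

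\begin{theorem}\label{thm:hubbard}
Let $d\ge2$.
\begin{itemize}
\item[(a)] If $U$ is large enough and $L^d\le U$, then $|E^U_\nu-E_\nu|\le C/U$ for $\nu=0,1$. Under the additional condition $L^d\le U$, Theorem~\ref{thm:energy} holds for $E_1^U-E_0^U$, and \eqref{shape} holds for the one-hole ground states of $H^U$.
\item[(b)] There are constants $c,C>0$ such that the following holds for all large even $L$. If $U\ge CL^{d+2}$, then every ground state of $H^U$ with $L^d-1$ electrons has the maximal spin $(L^d-1)/2$. If $0\le U\le cL^{d+2}$, then none has.
\end{itemize}
\end{theorem}

\begin{proof}
We make the usual second order elimination of doubly occupied sites quantitative. Write $T=T_-+T_0+T_+$, where $T_\pm$ changes $D$ by $\pm1$, and let $\Psi_k$ be the component of $\Psi$ with $D=k$.

A hop that preserves $D$ involves an empty or a doubly occupied site, and there are $2k+\nu$ such sites. Further, $T_+=\sum T_{ab}$, where the sum runs over ordered pairs of neighbors and $T_{ab}$ moves an electron from a singly occupied site $b$ to a singly occupied site $a$. The range of $T_{ab}$ lies in that of $n_{a\uparrow}n_{a\downarrow}$. By the Schwarz inequality,
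\begin{equation}\label{Tbounds}
 \|T_0\Psi_k\|\le C(k+1)\|\Psi_k\|,\qquad \|T_+\Psi_k\|^2\le C(k+1)L^d\|\Psi_k\|^2 .
\end{equation}
On the subspace $D=0$ we have $T_{ab}^*T_{ab}=2P_{ab}$ if $a$ and $b$ are occupied. There, $T_{a'b'}^*T_{ab}$ vanishes unless $a'=a$, and for $b'\ne b$ it vanishes unless the hole is at $b'$. Hence, on this subspace,
\begin{equation}\label{second}
 \|T_-T_+-4\bar X\|\le C,\qquad T_-T_+\le8d\,\bar X,
\end{equation}
where $\bar X=X$ if $\nu=0$.

Let $L^d\le U$ with $U$ large. We use
\begin{equation}\label{square}
 2\Rea\sprod{\Psi_{k+1}}{T_+\Psi_k}\ge-a_k\|\Psi_{k+1}\|^2-a_k^{-1}\|T_+\Psi_k\|^2,
\end{equation}
with $a_0=U-C_1$ and $a_k=U/2$ for $k\ge1$. If $C_1=C_1(d)$ is large, then by \eqref{Tbounds} the total coefficient of $\|\Psi_k\|^2$ is nonnegative for every $k\ge1$. Therefore
\begin{equation}\label{elim}
 \sprod{\Psi}{H^U\Psi}\ge\sprod{\Psi_0}{(T_0-a_0^{-1}T_-T_+)\Psi_0}\ge\sprod{\Psi_0}{H\Psi_0}-\frac CU\|\Psi_0\|^2 .
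\end{equation}
In the last step we used \eqref{second} and $\|\bar X\|\le dU$.

(a) Since $E_\nu\le0$, \eqref{elim} gives $E_\nu^U\ge E_\nu-C/U$. Conversely, let $\Psi_0$ be a normalized ground state of $H$. By \eqref{Tbounds} and \eqref{second}, the vector $\Psi_0-U^{-1}T_+\Psi_0$ has squared norm $1+O(1/U)$, and the quadratic form of $H^U$ on it is $E_\nu+O(1/U)$. As $|E_\nu|\le C$, we obtain $E^U_\nu\le E_\nu+C/U$. The claim about Theorem~\ref{thm:energy} follows because $R^2/U\le R^{-d}$.

Now let $\Psi$ be a normalized one-hole ground state of $H^U$, and let $\Psi'=\Psi-\Psi_0$. Using \eqref{square} for $k\ge1$ only, we find $H^U\ge UD/2$ on vectors with no component in $D=0$. Since $E_1^U\le0$, the eigenvalue equation yields
$$
 \frac U2\sprod{\Psi}{D\Psi}\le\sprod{\Psi'}{(H^U-E^U_1)\Psi'}=-\sprod{\Psi_1}{T_+\Psi_0}\le C\sqrt U\,\sprod{\Psi}{D\Psi}^{1/2}.
$$
So $\sprod{\Psi}{D\Psi}\le C/U$. By \eqref{elim}, the $t$--$J$ energy of $\Psi_0/\|\Psi_0\|$ is at most $E_1+C/U$, and Theorem~\ref{thm:shape} applies to this vector. Since $G(f)$ commutes with $D$ and is bounded by a constant times $D+1$, the contribution of $\Psi'$ tends to zero.

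(b) States of maximal spin have $D=0$, and their lowest energy is $-2d$ for every $U$. Let $U\ge CL^{d+2}$ with $C$ large, and let $\psi$ represent $\Psi_0\otimes|{\uparrow}\rangle$. We combine the first inequality in \eqref{elim}, the second one in \eqref{second}, and \eqref{path1} for $A=\Lambda$. This gives
$$
 \sprod{\Psi}{(H^U+2d)\Psi}\ge\DD(\psi)-\frac{16d}{U}\sprod{\psi}{\bar X\psi}+2d\|\Psi-\Psi_0\|^2\ge\frac12\DD(\psi)+2d\|\Psi-\Psi_0\|^2 .
$$
A ground state therefore satisfies $\Psi=\Psi_0$ and $\DD(\psi)=0$. By \eqref{path2} it is symmetric in the spins of all electrons, which means that its spin is maximal.

For the converse, $E_1^U$ is nondecreasing in $U$, so it suffices to show that $E_1^U<-2d$ at $U=cL^{d+2}$. In \eqref{trial} let $A$ be a cube of side $L/2$ and $\phi$ its Dirichlet ground state. The complement of $A$ contains at least $L^d/2$ bonds, so the N\'eel state gives $\|X_{\Lambda\setminus A}\|\ge L^d/4$. For large $L$ we have $L^d\le U$, and by (a),
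$$
 E_1^U+2d\le\frac{C}{L^2}-\frac{L^d}{U}+\frac CU .
$$
The right-hand side is negative if $c$ is small and $L$ is large.
\end{proof}

\end{document}
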